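\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.54cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}

\title{Non-formality of surfaces via formal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed oriented surface of genus at least two is not formal over any field of positive characteristic. In fact its cochains have no symmetric Frobenius model, and the same holds for certain simply connected projective manifolds. The defect is measured by a formal group. We attach a preprojective algebra to every one-dimensional formal group law, and show that these classify the integral forms of $2$-Calabi--Yau algebras with a given wild quiver. For sheaves on a K3 surface the group that appears is the formal Brauer group. Hence the Kaledin--Lehn formality conjecture holds for a K3 surface in characteristic $p$ if and only if the surface is supersingular.
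\end{abstract}

\maketitle

\section{Introduction}

For a closed simply connected $d$-manifold $M$, Lambrechts and Stanley \cite{LS} construct a Frobenius algebra $A$ with
\[
A\simeq C^\bullet(M,\Q).
\]
More generally, in characteristic zero any right Calabi--Yau structure can be represented by a strictly cyclic pairing \cite{KS}. Such models are the input for algebraic string topology (see for instance \cite{WW}), and for $d=2$ they force formality \cite{VdB,Dav}.

In characteristic $2$, Menichi \cite{Men} found that the Frobenius algebra $H^\bullet(S^2)$ gives the wrong string topology. McGowan, Naef and O'Callaghan \cite{MNO} explained this: the Calabi--Yau structure coming from constant loops is not the one coming from the Frobenius pairing. This leaves open whether some strict model always exists, and what controls the defect in general.

Call a linear map $\tau\colon A^d\to k$ on a dg- or $A_\infty$-algebra a \emph{strict trace} if it kills graded commutators and $\tau\circ m_n=0$ for $n\ne2$. The counit of a symmetric Frobenius dg-algebra is one, as is $\langle-,1\rangle$ on a unital cyclic $A_\infty$-algebra.

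\begin{theorem}\label{thm:nonformal}
Let $k$ be a field of characteristic $p>0$ and let $g\ge2$. Let $M$ be either the closed oriented surface of genus $g$, or the blow-up of $\CP^{2p+1}$ along a smooth curve of genus $g$. Then every strict trace on an algebra quasi-isomorphic to $C^\bullet(M,k)$ vanishes on the top cohomology. In particular $C^\bullet(M,k)$ is not formal as an associative algebra, and has no commutative, symmetric Frobenius or unital cyclic model.
\end{theorem}

These manifolds are K\"ahler, hence formal over $\Q$ by \cite{DGMS}. Their integral cohomology is torsion free, and the blow-ups are simply connected.

Theorem \ref{thm:nonformal} comes from a complete description of the higher products. A quiver $Q$ determines a graded Frobenius algebra $H_Q$ in degrees $0,1,2$. For one vertex with $g$ loops this is the cohomology of the surface of genus $g$. An $A_\infty$-structure on $H_Q$ amounts to a series
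\[
r=\sum_{a\in Q}(aa^*-a^*a)+\text{higher terms}.
\]
Given a formal group law $F$, we show that up to a change of variables there is exactly one such $r$ whose eigenvalues, in every matrix representation, \emph{add up to zero under $F$}. We write $A_F(Q)$ for the resulting $A_\infty$-algebra.

\begin{theorem}\label{thm:geometry}
Let $k$ be any field, and let $X$, $E_1,\dots,E_m$ and $F$ be one of the following:
\begin{enumerate}
\item[(a)] a closed connected oriented topological surface, $k$-local systems of finite rank, and the multiplicative group law;
\item[(b)] a K3 surface over $k$, coherent sheaves, and the formal Brauer group of $X$;
\item[(c)] an abelian surface over $k$, vector bundles, and the formal Brauer group of $X$.
\end{enumerate}
Assume that $\Hom(E_i,E_j)$ is $k$ for $i=j$ and $0$ otherwise, and put $E=\bigoplus E_i$. Then $\Ext^\bullet(E,E)\cong H_Q$ for a quiver $Q$, and
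\[
\RHom(E,E)\simeq A_F(Q).
\]
\end{theorem}

Kaledin and Lehn \cite{KL} conjectured that $\RHom(E,E)$ is formal for polystable sheaves on a complex K3 surface. This was proved by Budur and Zhang \cite{BZ}; see also \cite{BMM,Dav}. Theorem \ref{thm:geometry} recovers it, since formal groups in characteristic zero are additive, and it decides the question in characteristic $p$. Call $Q$ \emph{wild} if it is connected and neither Dynkin nor extended Dynkin.

\begin{cor}\label{cor:K3}
Let $X$ be a K3 surface over an algebraically closed field of characteristic $p$, whose formal Brauer group has height $h$.
\begin{enumerate}
\item If $X$ is supersingular, meaning $h=\infty$, then $\RHom(E,E)$ is formal for every polystable sheaf $E$.
\item Let $h<\infty$ and let $E$ be as in Theorem \ref{thm:geometry}, with $Q$ wild. Then $\RHom(E,E)$ has a minimal model with $m_n=0$ for $2<n<2p^h$, but none with $m_n=0$ for $2<n\le 2p^h$.
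\end{enumerate}
Part (2) applies to every stable sheaf with $\dim\Ext^1(E,E)\ge4$, such as the ideal sheaf of two points.
\end{cor}

The next result shows that formal groups are forced on us, and that none of the formal group is lost.

\begin{theorem}\label{thm:classification}
Let $Q$ be wild and let $R$ be a commutative ring.
\begin{enumerate}
\item Two formal group laws $F,G$ over $R$ are isomorphic if and only if $A_F(Q)\cong A_G(Q)$.
\item Let $R$ be a domain of characteristic zero with fraction field $K$. A minimal $A_\infty$-structure on $H_Q$ over $R$ becomes formal over $K$ if and only if it is isomorphic to $A_F(Q)$ for some formal group law $F$ over $R$.
\end{enumerate}
\end{theorem}

Over $K$, being formal is equivalent to admitting a right Calabi--Yau structure, by the results quoted above. So the integral forms in (2) are those that are $2$-Calabi--Yau over $K$, and they are classified by one-dimensional formal groups. By (1), the derived endomorphisms of one simple sheaf with $\dim\Ext^1\ge4$ determine the formal Brauer group of a K3 surface over any field. The defect computed in \cite{MNO} is the first non-linear coefficient of $F$; see the end of Section \ref{sec:cech}.

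The closest earlier results that I know of concern Dynkin configurations. Etg\"u and Lekili \cite{EL} found non-formality for plumbings of $2$-spheres of type $D$ in characteristic $2$, and Kaplan \cite{Kap} compared additive and multiplicative preprojective algebras of Dynkin type. Matsumoto \cite{Mat} related the height of a K3 surface to the types of its rational double points. These phenomena are confined to $p\le5$. Projective varieties with non-zero Massey products mod $p$ go back to Ekedahl \cite{Eke}.

\subsection{Acknowledgements}
Several ideas are borrowed. Controlling obstructions by a determinant is the method of Mukai \cite{Muk} and Artamkin. The torsion classes $\gamma_n$ below are those of the Hesselholt--Rains conjecture, proved by Schedler \cite{Sch}. The reduction from sheaves to vector bundles follows \cite{BZ}, and transporting Massey products to a blow-up follows \cite{BT}.

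\subsection{Conventions}
Gradings are cohomological. We use the bar sign convention, so the $A_\infty$-equations have no signs on inputs of odd degree. Algebras with marked idempotents $e_1,\dots,e_m$ are treated as categories with $m$ objects. Except in the proof of Theorem \ref{thm:nonformal}, minimal models and their morphisms are strictly unital and fix the $e_i$. Over a field such models exist and are unique up to isomorphism \cite{LH}.

Formal group laws are commutative and one-dimensional. For $n\ge2$ let $\nu(n)=p$ if $n$ is a power of the prime $p$, and $\nu(n)=1$ otherwise. Put
\[
C_n(t_1,\dots,t_N)=\frac{(t_1+\dots+t_N)^n-t_1^n-\dots-t_N^n}{\nu(n)}\in\Z[t_1,\dots,t_N].
\]
We write $F\equiv G+cC_n$ if $F(s,t)=G(s,t)+cC_n(s,t)$ up to terms of degree $>n$. We use the following results of Lazard \cite{Laz}.
\begin{itemize}
\item The universal law is defined over a torsion-free ring.
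\item If $F$ and $G$ agree in degrees $<n$, then $F\equiv G+cC_n$ for some $c$. For given $G$, every $c$ occurs.
\item Over a field of characteristic $p$, a law of infinite height is isomorphic to $s+t$. A law of height $h<\infty$ is isomorphic to some $F\equiv s+t+cC_{p^h}$ with $c\neq0$.
\end{itemize}

\subsection{Organisation of the paper}
In Section 2 we rewrite $A_\infty$-structures on $H_Q$ as relations in a path algebra. Section 3 constructs $A_F(Q)$ and finds its first higher product. In Section 4 we compute the relation of a surface from \v Cech cochains. The main theorems are deduced in Section 5.

\section{Minimal models in dimension two}

Let $R$ be a commutative ring and $Q$ a finite quiver. Its double has an extra arrow $a^*$ opposite to each arrow $a$ of $Q$. Let $T=\prod_{j\ge0}T_j$ be the completed path algebra of the double, graded by length, and let $\m=\prod_{j>0}T_j$. We write $f_j$ for the part of $f\in T$ in $T_j$, and call $f$ \emph{diagonal} if it lies in $\bigoplus_i e_iTe_i$. Ideals and commutator subspaces are always closed. Automorphisms of $T$ fix $T_0=\bigoplus_i Re_i$ and preserve $\m$. Put
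\[
\omega=\sum_{a\in Q}[a,a^*],\qquad J=(\omega),\qquad \Pi=T/J,\qquad |T|=T/[T,T],\qquad |\Pi|=\Pi/[\Pi,\Pi].
\]
Thus $\Pi$ is the completed preprojective algebra. For $j>0$ the module $|T|_j$ is free on the closed paths of length $j$ up to rotation. The class of $f$ in $|T|$ is denoted $|f|$.

Consider the graded module with basis the $e_i$ in degree $0$, one element $\xi_x$ in degree $1$ for each arrow $x$ of the double, and one element $\eta_i$ in degree $2$ for each vertex. A diagonal $r\in\m^2$ makes it into a minimal $A_\infty$-algebra $A_r$. For a path $x_1\cdots x_n\in e_iT$ we set
\[
m_n(\xi_{x_1},\dots,\xi_{x_n})=(\text{coefficient of }x_1\cdots x_n\text{ in }r)\,\eta_i .
\]
For degree reasons there are no other operations on inputs of positive degree, and no equations to check.

\begin{definition}
We put $H_Q=A_\omega$. A \emph{relation} is a diagonal element $r\equiv\omega\bmod\m^3$. Relations $r,r'$ are \emph{equivalent} if an automorphism of $T$ carries the ideal $(r')$ onto $(r)$.
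\end{definition}

So the minimal $A_\infty$-structures on the algebra $H_Q$ are the $A_r$ with $r$ a relation.

\begin{lemma}\label{lm:dictionary}
$A_r\cong A_{r'}$ if and only if the relations $r$ and $r'$ are equivalent.
\end{lemma}

\begin{proof}
The dual of the bar construction of $A_r$ is obtained from $T$ by freely adjoining a loop $z_i$ of degree $-1$ at each vertex, with $dz_i=e_ir$. An $A_\infty$-isomorphism is an isomorphism of these complete dg-algebras. In degree $0$ it is an automorphism of $T$ matching the ideals of boundaries.

Conversely, let $\phi$ carry $(r')$ onto $(r)$. Write $\phi(e_ir')=\sum u\,e_lr\,v$ and send $z_i$ to $\sum uz_lv$. (At a vertex without arrows, send $z_i$ to itself.) The linear term is $\lambda_iz_i$, and $\lambda_i$ is a unit because the two ideals have the same quadratic parts. Hence this map is an isomorphism.
\end{proof}

\begin{lemma}\label{lm:commutator}
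Let $j\ge3$ and let $f\in T_j$ be diagonal with $|f|=0$. There is an automorphism $\phi$, equal to the identity modulo $\m^{j-1}$, such that $\phi(r)\equiv r+f\bmod\m^{j+1}$ for every relation $r$.
\end{lemma}

\begin{proof}
Rotating one letter at a time, write $f=\sum_x[x,v_x]$ with $v_x\in T_{j-1}$ running opposite to $x$. Take $\phi(a^*)=a^*+v_a$ and $\phi(a)=a-v_{a^*}$.
\end{proof}

\begin{lemma}\label{lm:obstruction}
Let $Q$ be connected, let $j\ge3$, and let $r$ be a relation such that $|r|$ vanishes in degrees $<j$. Suppose $r$ is equivalent to a relation $r'\equiv\omega\bmod\m^{j+1}$. Then $|r_j|$ maps to zero in $|\Pi|$.
\end{lemma}

\begin{proof}
We may assume that $Q$ has an arrow. By Lemma \ref{lm:commutator} we may also assume $r\equiv\omega\bmod\m^j$, since the automorphisms used do not change the degree $j$ part of $|r|$.

Let $\phi(r')=\sum v\,r\,w$ generate $(r)$, and put $u=\sum wv$. Then $|ur|=|\phi(r')|$ vanishes in degrees $\le j$. Write $u_0=\sum\lambda_ie_i$. The quadratic part of $\phi(r')$ is $u_0\omega$, so the $\lambda_i$ are units. The equation $|u_0\omega|=0$ says that they agree at the two ends of every arrow, so $u_0$ is a scalar. In degree $j$ we get $u_0|r_j|+|u_{j-2}\,\omega|=0$.
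\end{proof}

\section{The preprojective algebra of a formal group}

\subsection{Traces}
For a dimension vector $\mathbf n=(n_i)$ with sum $N$, let $P_{\mathbf n}$ be the ring of power series over $R$ in the matrix entries of a representation of the double of $Q$. Let
\[
\rho\colon T\to M_N(P_{\mathbf n})
\]
be the generic representation. An identity involving $\rho$ is always meant for all $\mathbf n$.

\begin{lemma}\label{lm:separate}
Let $f\in T_j$ with $j>0$. Each coefficient of $|f|$ is a value of the polynomial $\tr\rho(f)$ at matrices with entries $0$ and $1$. In particular $\tr\rho(f)=0$ implies $|f|=0$.
\end{lemma}

\begin{proof}
Write a closed path of length $j$ as $w=v^s$, where $v$ has length $l$ and is not a proper power. Take the representation with one basis vector for each of the $l$ positions in $v$, in which each letter of $v$ joins its two adjacent positions. The $l$ rotations of $v$ are distinct. So a closed path of length $j$ has trace $1$ if it is a rotation of $w$, and trace $0$ otherwise.
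\end{proof}

A symmetric power series in $t_1,\dots,t_N$ can be evaluated on an $N\times N$ matrix $\mu$ with topologically nilpotent entries. We write it in the elementary symmetric functions and substitute the coefficients of $\det(1+s\mu)$. Over $\Z$ we have $\tr\rho(\omega)=0$, and so $\tr\rho(\omega^n)=-\nu(n)\,C_n(\rho(\omega))$. By Lemma \ref{lm:separate} the class
\[
\gamma_n=|\omega^n|/\nu(n)\in|T|_{2n}
\]
has integer coefficients. It is therefore defined over every $R$, and satisfies
\begin{equation}\label{eq:gamma}
\tr\rho(\gamma_n)=-C_n(\rho(\omega)).
\end{equation}

\begin{definition}
For a formal group law $F$, let $\tr_F\mu$ be the value of $t_1+_F\dots+_Ft_N$ on $\mu$. An element $r\in\m$ is \emph{$F$-traceless} if $\tr_F\rho(r)=0$.
\end{definition}

Automorphisms $\phi$ of $T$ preserve this property, because $\rho\circ\phi$ is a specialization of $\rho$. For a homomorphism $f\colon F\to G$ of formal group laws we have
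\begin{equation}\label{eq:hom}
\tr_Gf(\mu)=f(\tr_F\mu).
\end{equation}
Indeed, evaluating a symmetric series on $f(\mu)$ is the same as substituting $f(t_i)$ for $t_i$ and evaluating on $\mu$. This is a universal identity over $\Z$, so it can be checked on diagonal matrices.

\begin{example}
The relation $\omega$ is traceless for the additive law. For the multiplicative law $s+t+st$ we have $\tr_F\mu=\det(1+\mu)-1$. So $\prod_a(1+aa^*)(1+a^*a)^{-1}-1$ is $F$-traceless. It defines the completed multiplicative preprojective algebra of \cite{CBS} with parameter $1$.
\end{example}

\subsection{Existence and uniqueness}

\begin{lemma}\label{lm:compare}
Let $F\equiv G+cC_n$. Let $r$ be an $F$-traceless relation and $r'$ a $G$-traceless relation, with $r\equiv r'\bmod\m^j$ for some $3\le j\le2n$. Then
\[
|r_j-r'_j|=\begin{cases}0&\text{if }j<2n,\\ c\,\gamma_n&\text{if }j=2n.\end{cases}
\]
\end{lemma}

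\begin{proof}
By induction on $N$, the $F$-sum and the $G$-sum of $t_1,\dots,t_N$ differ by $cC_n(t_1,\dots,t_N)$ up to terms of degree $>n$. The entries of $\rho(r)$ and $\rho(r')$ have order at least $2$. Hence, modulo terms of order $>j$,
\[
\tr_F\rho(r)-\tr_G\rho(r)=c\,C_n(\rho(\omega)),\qquad
\tr_G\rho(r)-\tr_G\rho(r')=\tr\rho(r_j-r'_j).
\]
The left sides add up to zero. Now apply \eqref{eq:gamma} and Lemma \ref{lm:separate}.
\end{proof}

\begin{proposition}\label{prop:darboux}
Let $F$ be a formal group law over $R$.
\begin{enumerate}
\item There is an $F$-traceless relation, and it is unique up to an automorphism of $T$.
\item If $F\equiv G+cC_n$ and $r'$ is a $G$-traceless relation, then there is an $F$-traceless relation $r\equiv r'\bmod\m^{2n}$, and $|r_{2n}-r'_{2n}|=c\gamma_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
For existence it is enough to treat the universal law. Then $R$ is torsion free, and $F$ has a logarithm $\ell$ over $R\otimes\Q$. Suppose $r$ is a relation for which $\tr_F\rho(r)$ vanishes in orders $<j$. For $j=3$ we can take $r=\omega$. By \eqref{eq:hom},
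\[
\ell(\tr_F\rho(r))=\tr\rho(\ell(r)).
\]
So the order $j$ part of $\tr_F\rho(r)$, which has coefficients in $R$, equals $\tr\rho(\ell(r)_j)$. By Lemma \ref{lm:separate} there is a diagonal $f\in T_j$, with coefficients in $R$, such that $|f|=|\ell(r)_j|$. Then $\tr_F\rho(r-f)$ vanishes in orders $\le j$. We continue and pass to the limit.

For (2), start from any $F$-traceless $r$ and apply Lemmas \ref{lm:compare} and \ref{lm:commutator} for $j=3,\dots,2n-1$. Lemma \ref{lm:compare} then gives the last assertion. When $G=F$ this process continues for all $j$, and the automorphisms converge. This proves uniqueness.
\end{proof}

\begin{definition}
We put $A_F(Q)=A_r$ for an $F$-traceless relation $r$, and call $T/(r)$ the \emph{preprojective algebra of $F$}.
\end{definition}

Isomorphic laws give isomorphic algebras. If $f=\lambda t+\cdots$ is an isomorphism $F\to G$, then $f(r)$ is $G$-traceless by \eqref{eq:hom} and generates the same ideal as $r$. It becomes a relation after the substitution $a\mapsto\lambda^{-1}a$, $a^*\mapsto a^*$.

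\subsection{The first higher product}
The classes $\gamma_n$ are torsion in $|\Pi|$ over $\Z$. We recall what is known about this group.

\begin{theorem}[Etingof--Eu \cite{EE}, Etingof--Ginzburg \cite{EG}, Schedler \cite{Sch}]\label{thm:known}
Let $Q$ be wild, let $R=\Z$, and let $\mathsf A$ be the adjacency matrix of the double of $Q$.
\begin{enumerate}
\item Each $\Pi_j$ is a free abelian group, and the matrix Hilbert series of $\Pi$ is $\mathsf h(t)=(1-\mathsf At+t^2)^{-1}$.
\item $\prod_{j\ge1}(1-t^j)^{-\operatorname{rank}|\Pi|_j}=(1-t^2)^{-1}\prod_{s\ge1}\det\mathsf h(t^s)$.
\item If $j=2n$ with $n=p^l$, $p$ prime and $l\ge1$, the torsion subgroup of $|\Pi|_j$ has order $p$ and is generated by $\gamma_n$. For all other $j$ it is zero.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lm:nonzero}
If $Q$ is wild, $R=k$ is a field of characteristic $p$, and $q=p^l>1$, then $\gamma_q\ne0$ in $|\Pi|$.
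\end{lemma}

\begin{proof}
This follows from Theorem \ref{thm:known}(3), since the torsion subgroup is a direct summand. We also give a direct proof for one vertex with $g\ge2$ loops. This makes Theorem \ref{thm:nonformal}, and Corollary \ref{cor:K3} for a single sheaf, independent of Theorem \ref{thm:known}.

Setting the other loops to zero, we may assume $g=2$, so $\omega=\omega'+\omega''$ with $\omega'=[a,a^*]$ and $\omega''=[b,b^*]$. Let $D=D_1*D_2$ be the free product of two copies of $M_p(k)$. We first construct a trace $\theta\colon D\to k$ which is the matrix trace on $D_1$ and zero on $D_2$. These agree on $1$, because $p=0$ in $k$.

Choose linear maps $\lambda\colon D_i\to k$ with $\lambda(1)=1$. Then $D$ is the direct sum of $k$ and the alternating tensor products of their kernels. On alternating words of length $\ge2$, let $\theta$ be zero if the length is even, and set $\theta(wvw')=\lambda(w'w)\theta(v)$ if it is odd, where $w,w'$ are the outer letters. Then
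\[
\theta(xvy)=\lambda(yx)\theta(v)
\]
for all $x,y\in D_i$ and all alternating words $v$ that begin and end in the other factor. So $\theta$ kills $[D_1,D]$ and $[D_2,D]$, and is a trace.

Choose $X,Y\in M_p(k)$ with $[X,Y]=1$, for instance $d/dt$ and $t$ acting on $k[t]/t^p$. Send $(a,a^*)$ to $(X,Y)$ in $D_1$, and $(b,b^*)$ to $(Y,X)$ in $D_2$. Then $\omega\mapsto0$, so $\theta$ defines a functional on $|\Pi|_{2q}$. A word of length $q$ that involves both $\omega'$ and $\omega''$ has a rotation orbit of size divisible by $p$. So over $\Z$ the class $\gamma_q$ is
\[
|\omega'^q|/p+|\omega''^q|/p
\]
plus an integer combination of such words. These words map to $\pm1$, which $\theta$ kills, and the second term maps into $D_2$. By \eqref{eq:gamma}, the value of $\theta$ on the first term is $-C_q(1,\dots,1)=1-p^{q-1}=1$, where there are $p$ arguments.
\end{proof}

\begin{proposition}\label{prop:height}
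Let $F$ be a formal group law of height $h<\infty$ over a field of characteristic $p$, and let $q=p^h$. Then $A_F(Q)\cong A_r$ for a relation with
\[
r\equiv\omega\bmod\m^{2q},\qquad |r_{2q}|=c\,\gamma_q,\qquad c\neq0.
\]
If $Q$ is wild, no equivalent relation is congruent to $\omega$ modulo $\m^{2q+1}$.
\end{proposition}

\begin{proof}
We may assume $F\equiv s+t+cC_q$. Apply Proposition \ref{prop:darboux}(2) with $r'=\omega$, and then Lemmas \ref{lm:obstruction} and \ref{lm:nonzero}.
\end{proof}

For Theorem \ref{thm:classification} we need two further consequences of Theorem \ref{thm:known}.

\begin{lemma}\label{lm:ideal}
Let $Q$ be wild and $R$ arbitrary.
\begin{enumerate}
\item For any relation $r$, the lowest-order terms of elements of $(r)$ are exactly the homogeneous elements of $J$.
\item Let $\delta\in J$ be homogeneous of degree $j\ge3$. If $j$ is odd and $|\delta|=0$, then $\delta\in[T,J]$. If $j=2n$ and $|\delta|=c\gamma_n$, then $\delta\in\lambda\omega^n+[T,J]$ for some $\lambda\in R$ with $\nu(n)\lambda=c$.
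\end{enumerate}
\end{lemma}

\begin{proof}
Over $\Z$, choose homogeneous bases of the $e_i\Pi e_{i'}$ and lift them to elements $b\in e_iTe_{i'}$. The composable products $b_0\omega b_1\cdots\omega b_s$, $s\ge0$, span each $T_j$. They are counted by $\mathsf h(1-t^2\mathsf h)^{-1}=(1-\mathsf At)^{-1}$, so they form a basis, over $\Z$ and hence over $R$. It follows that the products $b_0rb_1\cdots rb_s$ form a topological basis of $T$. Those with $s\ge1$ span $(r)$. This gives (1).

For (2), work over $\Z$ again. The quotient $J/[T,J]$ is spanned by the closed words $\omega b_1\cdots\omega b_s$, $s\ge1$, up to rotation. Let $N_j$ be their number in degree $j$. The usual count of cyclic words gives
\[
\prod_j(1-t^j)^{-N_j}=\prod_s\det\bigl(1-t^{2s}\mathsf h(t^s)\bigr)^{-1},\qquad
\prod_j(1-t^j)^{-\operatorname{rank}|T|_j}=\prod_s\det(1-\mathsf At^s)^{-1}.
\]
Since $1-t^2\mathsf h=(1-\mathsf At)\mathsf h$, Theorem \ref{thm:known}(2) yields $N_j=\operatorname{rank}|T|_j-\operatorname{rank}|\Pi|_j$ for $j\ge3$. So these words are linearly independent in $|T|_j$, and
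\[
0\to(J/[T,J])_j\to|T|_j\to|\Pi|_j\to0
\]
is a free resolution. Its terms commute with base change. Over $R$ the first map therefore has kernel $\operatorname{Tor}^{\Z}_1(|\Pi|_j,R)$.

By Theorem \ref{thm:known}(3) this kernel is zero, and the claim is clear, unless $j=2n$ and $\nu(n)=p$. In that case $p\gamma_n=|\omega^n|$, so the kernel consists of the $\lambda''\omega^n$ with $p\lambda''=0$. Also $c\gamma_n=|\delta|$ vanishes in $|\Pi|_j\otimes R$, where $\gamma_n$ generates a summand $R/p$. So $c=p\lambda'$ for some $\lambda'$, and $\delta-\lambda'\omega^n$ lies in the kernel. Take $\lambda=\lambda'+\lambda''$.
\end{proof}

\section{\v Cech cochains}\label{sec:cech}

Let $X$ and $E=\bigoplus E_i$ be as in Theorem \ref{thm:geometry}, and assume in this section that the $E_i$ are locally free. In case (a), let $\cO$ be the constant sheaf $k$. In all cases $H^2(X,\cO)\cong k$, and composition followed by the trace gives perfect pairings
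\[
\Ext^s(E_j,E_i)\otimes\Ext^{2-s}(E_i,E_j)\to H^2(X,\cO).
\]
In particular $\Ext^2(E_i,E_j)=0$ for $i\neq j$, and the trace is an isomorphism on $\Ext^2(E_i,E_i)$.

We fix a finite ordered acyclic open cover $(U_\alpha)$ with $2$-dimensional nerve, such that the $E_i$ are free on triple intersections. In case (a), take the open stars of a triangulation. In cases (b) and (c), take the complements of three hypersurface sections with no common point. We choose the first section so that the $E_i$ are free on its complement, and the other two by prime avoidance. The ordered \v Cech complex
\[
A=\check C^\bullet\bigl((U_\alpha),\mathcal End(E)\bigr)
\]
with the Alexander--Whitney product is a model for $\RHom(E,E)$, and $A^s=0$ for $s>2$.

For a finite-dimensional nilpotent commutative $k$-algebra $\n$ put
\[
\Phi(\n)=H^2(X,1+\cO\otimes\n).
\]
Our cover computes this group, as one sees by filtering by powers of $\n$. In case (a) we have $\Phi(\n)=1+\n$. In cases (b) and (c), $\Phi$ is by definition the formal Brauer group, which is a one-dimensional formal Lie group by Artin and Mazur \cite{AM}.

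Fix a \v Cech cochain $\eta$ representing a generator of $H^2(X,\cO)$. The map $t\mapsto[1+\eta t]$ from the formal line to $\Phi$ is an isomorphism on tangent spaces, hence a coordinate. Let $F$ be the group law in this coordinate:
\begin{equation}\label{eq:law}
[(1+\eta s)(1+\eta t)]=[1+\eta F(s,t)].
\end{equation}
Here and below, $2$-cochains are multiplied separately on each triple intersection. For a matrix $\mu$ over $\n$ we obtain
\begin{equation}\label{eq:det}
[\det(1+\eta\mu)]=[1+\eta\tr_F\mu].
\end{equation}
Indeed, the coordinate of the left side is a universal power series in the coefficients of $\det(1+s\mu)$. It is determined by its value on $\operatorname{diag}(t_1,\dots,t_N)$, where \eqref{eq:det} follows from \eqref{eq:law}.

\begin{proposition}\label{prop:cech}
There is a quiver $Q$ and an $A_\infty$-quasi-isomorphism $A_F(Q)\to A$.
\end{proposition}

\begin{proof}
Choose cocycles $\xi_x$ representing bases of the spaces $e_iH^1(A)e_j$. Let $T$ be the completed path algebra with one arrow $x\in e_iTe_j$ for each of them. The definitions of $A_r$ and $\rho$, and Lemma \ref{lm:separate}, do not require this quiver to be a double. Put
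\[
\mathcal A=\prod_{n\geq0}\bigoplus_{i,j}e_iAe_j\otimes e_iT_ne_j .
\]
On each triple intersection choose an idempotent endomorphism $\epsilon_i$ of $E_i$ of rank one. The cochain $\eta\epsilon_i$ has trace $\eta$. Since every $2$-cochain is closed,
\begin{equation}\label{eq:split}
A^2=dA^1\oplus\bigoplus_ik\,\eta\epsilon_i .
\end{equation}

We look for $y\in\mathcal A^1$, equal to $\sum_x\xi_x\otimes x$ plus longer paths, and for a diagonal $r\in\m^2$, such that $g_{\alpha\beta}=1+y_{\alpha\beta}$ satisfies
\begin{equation}\label{eq:curvature}
g_{\alpha\beta}\,g_{\beta\gamma}=\Bigl(1+\sum_i\eta\epsilon_i\otimes e_ir\Bigr)\,g_{\alpha\gamma}\qquad\text{for }\alpha<\beta<\gamma .
\end{equation}
In path length $1$ this holds because the $\xi_x$ are cocycles. In path length $n\ge2$ it prescribes $dy_n-\sum_i\eta\epsilon_i\otimes e_ir_n$ in terms of shorter components. So \eqref{eq:split} lets us solve it recursively.

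Define a strictly unital map $f\colon A_r\to A$ as follows. Let $f_n(\xi_{x_1},\dots,\xi_{x_n})$ be the coefficient of $x_1\cdots x_n$ in $y$. For $n\ge0$, let $f_{n+1}(\eta_i,\xi_{x_1},\dots,\xi_{x_n})$ be its coefficient in the $2$-cochain $\eta\epsilon_i\,g_{\alpha\gamma}$. Let the other components on inputs of positive degree be zero. We have
\[
(dy+y\smile y)_{\alpha\beta\gamma}=g_{\alpha\beta}g_{\beta\gamma}-g_{\alpha\gamma}.
\]
So \eqref{eq:curvature} is precisely the equation of an $A_\infty$-morphism on inputs of degree one. The other equations on inputs of positive degree take values in $A^{\ge3}=0$. By \eqref{eq:split}, $f$ is a quasi-isomorphism.

Now apply $\rho$ to \eqref{eq:curvature}, modulo any power of the maximal ideal of $P_{\mathbf n}$. The $g_{\alpha\beta}$ become local automorphisms of $\bigoplus_iE_i\otimes P_{\mathbf n}^{n_i}$. Take determinants. Because each $\epsilon_i$ has rank one, we get
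\[
\det g_{\alpha\beta}\cdot\det g_{\beta\gamma}=\det\bigl(1+\eta\,\rho(r)\bigr)\cdot\det g_{\alpha\gamma}.
\]
Thus $\det(1+\eta\rho(r))$ is a coboundary, and \eqref{eq:det} shows that $r$ is $F$-traceless.

Finally, $r_2$ is the pairing on $\Ext^1(E,E)$, which is perfect. The order $2$ part of $\tr_F\rho(r)=0$ gives $|r_2|=0$. This says that the pairing is alternating, also in characteristic $2$. In a symplectic basis compatible with the $e_i$, the quiver becomes the double of some $Q$ and $r_2=\omega$. Then $r$ is an $F$-traceless relation, so $A_r=A_F(Q)$.
\end{proof}

\begin{remark}
By \eqref{eq:law} we have $F(s,t)=s+t+\lambda st+\cdots$, where $\lambda[\eta]$ is the class of the pointwise square of $\eta$. In characteristic $2$ that square is $\eta\smile_2\eta$. For $X=S^2$, this is the cochain that \cite{MNO} obtain from the Hochschild cycle $1\otimes\eta\otimes\eta$ by restriction to constant loops. On the sphere $Q$ has no arrows, so $\lambda$ cannot affect the algebra. In genus at least two it appears in $m_4$.
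\end{remark}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{thm:geometry}]
For locally free $E_i$ this is Proposition \ref{prop:cech}. It remains to treat coherent sheaves on a K3 surface. For $n\gg0$, the spherical twist \cite{ST} in $\cO_X$ sends $E_i(n)[-1]$ to the kernel of the surjection $H^0(E_i(n))\otimes\cO_X\to E_i(n)$. Doing this twice replaces each $E_i$ by a second syzygy, which is locally free on a smooth surface. The functors used are Fourier--Mukai equivalences, so they preserve $\RHom(E,E)$ up to quasi-isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
The distinct stable summands of a polystable sheaf satisfy the hypothesis of Theorem \ref{thm:geometry}. If $h=\infty$, then $F$ is isomorphic to the additive law and $A_F(Q)\cong H_Q$. So the dg-category on these summands is formal, and hence so is the endomorphism algebra of any direct sum of copies of them. Part (2) is Proposition \ref{prop:height} together with Lemma \ref{lm:dictionary}. A stable sheaf with $\dim\Ext^1=2g$ has the quiver with $g$ loops, which is wild for $g\ge2$. For the ideal sheaf of two points, $g=2$.
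\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonformal}]
Let $\Sigma$ be the surface of genus $g$. By Theorem \ref{thm:geometry}(a) and Proposition \ref{prop:height} with $h=1$, we have $C^\bullet(\Sigma,k)\simeq A_r$, where $r\equiv\omega\bmod\m^{2p}$ and $|r_{2p}|=c\gamma_p$ with $c\neq0$. Write $\eta$ for the top class of $A_r$.

Suppose first that $M$ is the blow-up. Its exceptional divisor $Y$ is a $\CP^{2p-1}$-bundle over $\Sigma$, and the normal bundle $L$ of $Y$ restricts to $\cO(-1)$ on the fibres. Collapse $M$ onto the Thom space of $L$. The projection to $\Sigma$ and the classifying map of $L$ then give a map
\[
M\to\Sigma_+\wedge MU(1)\simeq\Sigma_+\wedge\CP^\infty .
\]
Let $u$ be the Thom class. The dg-algebra $C^\bullet(\CP^\infty,k)$ is quasi-isomorphic to the free algebra $k[u]$. So by the Eilenberg--Zilber theorem the reduced cochains of the target are modelled by the non-unital $A_\infty$-algebra $\mathcal N=A_r\otimes uk[u]$. The class $\eta u^{2p}$ pulls back to a class with integral $\int_Y\eta\,c_1(L)^{2p-1}=\pm1$. If instead $M=\Sigma$, put $\mathcal N=A_r$ and $u=1$.

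In both cases, any model $A'$ of $C^\bullet(M,k)$ receives a not necessarily unital $A_\infty$-morphism $f\colon\mathcal N\to A'$ such that $\kappa=f_1(\eta u^{2p})$ generates the top cohomology. Let $\tau$ be a strict trace on $A'$, extended by zero to the other degrees. We show that $\tau(\kappa)=0$.

Put $B=T/(J+\m^{2p+1})$ and $y=\sum_x\xi_xu\otimes x\in\mathcal N\otimes B$. Then
\[
\sum_nm_n(y,\dots,y)=\sum_n\eta u^n\otimes r_n=\eta u^{2p}\otimes r_{2p}.
\]
Let $y'=\sum_nf_n(y,\dots,y)$. In $B$ the element $r_{2p}$ is annihilated by $\m$ on both sides. So the equations for $f$ give
\[
\sum_nm_n(y',\dots,y')=\kappa\otimes r_{2p}.
\]
Write $y'=\sum\alpha_i\otimes b_i$, with $b_i$ homogeneous and $\alpha_i$ of odd degree. Apply $\tau$ to the first factor and pass to $B/[B,B]$ in the second. Only $m_2$ contributes, and its terms with $i\ne j$ cancel in pairs. In path length $2p$ we are left with
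\begin{equation}\label{eq:squares}
\tau(\kappa)\,c\,\gamma_p=\sum_{b_i\in\Pi_p}\tau(\alpha_i^2)\,|b_i^2|\qquad\text{in }|\Pi|_{2p}.
\end{equation}
By Lemma \ref{lm:nonzero} it suffices to show that the right side vanishes. For odd $p$ this holds because $2\alpha_i^2=[\alpha_i,\alpha_i]$.

For $p=2$, extend scalars to a perfect field. The map $b\mapsto|b^2|$ is additive, so the right side is $|b^2|$ for some $b\in T_2$. Map \eqref{eq:squares} to the commutative polynomial ring on the arrows. There $\gamma_2$ becomes zero, as it already does over $\Z$. Hence $b$ becomes zero too, so $b$ is a linear combination of elements $xx'+x'x$. Since $|(xx')^2|=|(x'x)^2|$, we get $|b^2|=0$.

For the last sentence of the theorem, note that a commutative, symmetric Frobenius or unital cyclic model has a strict trace which is non-zero on the top cohomology.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
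(1) One direction was shown in Section 3. Suppose $A_F(Q)\cong A_G(Q)$. By Lemma \ref{lm:dictionary} there are an $F$-traceless relation $r$ and a diagonal $G$-traceless element $r'$ which generate the same ideal $I$. As in Lemma \ref{lm:obstruction}, the equation $|r_2'|=0$ forces $r'_2$ to be $\omega$ times a unit of $R$. After rescaling $r'$ and the coordinate of $G$, we may assume that $r'$ is a relation.

Suppose that $r\equiv r'\bmod\m^j$ and that $F$ and $G$ agree in degrees $<j/2$. This holds for $j=3$. We modify $r'$ and $G$ so that it holds for $j+1$. Put $n=\lceil j/2\rceil$ and $\delta=r_j-r'_j$, and write $F\equiv G+cC_n$. By Lemma \ref{lm:ideal}(1) we have $\delta\in J$.

If $j$ is odd, Lemmas \ref{lm:compare} and \ref{lm:ideal}(2) give $\delta\in[T,J]$. If $j=2n$, they give $\delta\in\lambda\omega^n+[T,J]$ with $\nu(n)\lambda=c$. In that case put $f(t)=t+\lambda t^n$. Replace $r'$ by $f(r')$, and $G$ by
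\[
f\bigl(G(f^{-1}s,f^{-1}t)\bigr)\equiv G+cC_n .
\]
By \eqref{eq:hom} the new $r'$ is traceless for the new $G$, and it still generates $I$. Now $F$ and $G$ agree in degree $n$, and $\delta\in[T,J]$.

In both cases we can write $\delta=\sum_x[x,v_x]$ with $v_x\in J$. Each $v_x$ is the lowest-order term of an element of $I$. Use these elements in place of the $v_x$ in the proof of Lemma \ref{lm:commutator}. The resulting automorphism is the identity modulo $I$, so it preserves $I$. Applying it to $r'$ achieves $r\equiv r'\bmod\m^{j+1}$. The successive coordinate changes $f$ converge to an isomorphism $G\to F$.

(2) Every $F$ is isomorphic to the additive law over $K$, so $A_F(Q)$ becomes formal there. Conversely, let $r$ be a relation which is equivalent to $\omega$ over $K$. Suppose we have a law $F$ over $R$ and an $F$-traceless relation $r'\equiv r\bmod\m^j$. For $j=3$ we take the additive law and $r'=\omega$. Put $\delta=r_j-r'_j$, and let $\ell$ be the logarithm of $F$.

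Over $K$ we have $|\ell(r')|=0$, by \eqref{eq:hom} and Lemma \ref{lm:separate}. So $|\ell(r)|$ vanishes in degrees $<j$ and equals $|\delta|$ in degree $j$. The relation $\ell(r)$ generates the same ideal as $r$, so by Lemma \ref{lm:obstruction} the class $|\delta|$ vanishes in $|\Pi|$ over $K$. By Theorem \ref{thm:known}(3), over $R$ we can therefore write
\[
|\delta|=|v\omega|+c\gamma_n .
\]
Here $v\in T_{j-2}$ is diagonal, and the last term is present only when $j=2n$.

Replace $r$ by the equivalent relation $(1-v)r$. If the last term is present, also replace $F$ by a law $F'\equiv F+cC_n$, and $r'$ by the $F'$-traceless relation from Proposition \ref{prop:darboux}(2). Now $|\delta|=0$. By Lemma \ref{lm:commutator}, applying an automorphism to $r$ gives $r\equiv r'\bmod\m^{j+1}$.

All these modifications converge as $j\to\infty$. In the limit we obtain a formal group law $F$ over $R$, and an $F$-traceless relation equivalent to the original $r$.
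\end{proof}

\end{document}
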